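# The Boltzmann equation in a vessel far from equilibrium: stability and the exact relaxation rate at large Knudsen number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nonlinear Boltzmann equation in a bounded Lipschitz domain whose wall temperature is an arbitrary measurable function between two positive constants. At large Knudsen number we construct a steady state that attracts every initial datum of the same mass whose weighted supremum norm is at most a small multiple of the Knudsen number. Neither the wall nor the datum has to be close to equilibrium. The deviation is $O(t^{-3}e^{-\lambda t})$, where $\lambda$ is the least collision frequency of a molecule at rest in the steady state, and this exponent is exact. The estimates are uniform down to the collisionless gas. For that gas we obtain the sharp rate $t^{-d}$ and its leading constant in every dimension $d\ge2$. In $C^1$ domains the results also hold for general diffuse scattering kernels, including Cercignani–Lampis kernels and sliding walls.

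## 1. Introduction

Lods and Mokhtar-Kharroubi [LM1] ask how fast diffuse walls drive a collisionless gas to its steady state. They point to the role of this problem in the theory of the Boltzmann equation. We answer the collisionless question sharply for the physical wall laws, and we solve the corresponding nonlinear problem.

### 1.1 Setting

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected Lipschitz domain with diameter $D$ and outward normal $n$. Put $\mathcal O=\Omega\times\mathbb R^d$ and $\Gamma_\pm=\{(x,v)\in\partial\Omega\times\mathbb R^d:\pm v\cdot n(x)>0\}$. We consider

$$\partial_tf+v\cdot\nabla_xf=\varepsilon Q(f,f)\quad\text{in }\mathcal O,\tag{1}$$

$$f(t,x,v)=(1-\alpha(x))\,f(t,x,v-2(v\cdot n)n)+\alpha(x)\,Kf(t,x,v)\quad\text{on }\Gamma_-,\tag{2}$$

where

$$Kf(x,v)=\int_{u\cdot n>0}k(x,v,u)f(x,u)\,u\cdot n\,du,\qquad \int_{v\cdot n<0}k(x,v,u)|v\cdot n|\,dv=1.$$

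The parameter $\varepsilon\ge0$ is the inverse Knudsen number. When $\varepsilon>0$ we take $d=3$ and $Q(f,g)=Q^+(f,g)-f\,\nu[g]$, with

$$Q^+(f,g)(v)=\int_{\mathbb R^3}\!\int_{S^2}|v-u|^\gamma\, b\Big(\tfrac{v-u}{|v-u|}\cdot\omega\Big)f(v')g(u')\,d\omega\,du,\qquad \nu[g](v)=\int|v-u|^\gamma g(u)\,du.$$

Here $v',u'=\frac12(v+u)\pm\frac12|v-u|\omega$ and $-1<\gamma\le1$. The function $b\ge0$ is bounded, with $\int_{S^2}b\,d\omega=1$. Hard spheres correspond to $\gamma=1$ and constant $b$.

For $x\in\partial\Omega$ and a unit vector $\omega$ with $\omega\cdot n>0$, let $\ell(x,\omega)$ be the length of the chord of $\Omega$ issuing from $x$ in direction $-\omega$. Set $c_d=\int_{\omega\cdot n>0}\omega\cdot n\,d\omega$ and

$$\beta(\rho)=\operatorname*{ess\,inf}_{x\in\partial\Omega}\ \frac1{c_d}\int_{\omega\cdot n>0}\mathbf 1_{\{\ell(x,\omega)\ge\rho\}}\,\omega\cdot n\,d\omega .$$

The interior cone property gives $\beta(\rho)>0$ for small $\rho$. If $\Omega$ is $C^1$, short chords are uniformly almost tangent, so $\beta(\rho)\to1$ as $\rho\to0$.

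The functions $\alpha$ and $k$ need only be measurable. We assume the following throughout.

* **(W1)** $0<\alpha_0\le\alpha\le1$, and $\inf\{k(x,v,u):|u|,|v|\le R\}>0$ for every $R$.
* **(W2)** $k(x,v,u)\le m(x,|v|)\,e^{a'|u|^2}$, where $m(x,s)\le Ce^{-as^2}$ and $0\le a'<a$.
* **(W3)** With $\kappa=\sup_x c_d\int_0^\infty e^{a's^2}m(x,s)s^d\,ds$, there is $\rho>0$ such that $q:=\kappa\,(1-\alpha_0\beta(\rho))<1$.

Condition (W3) is automatic in the two main cases.

**Maxwell walls in any Lipschitz domain.** Here
$$k=M_{\theta(x)}(v),\qquad M_\theta(v)=(2\pi)^{-\frac{d-1}2}\theta^{-\frac{d+1}2}e^{-|v|^2/2\theta},$$
with any measurable $\alpha\ge\alpha_0$ and $0<\theta_-\le\theta(x)\le\theta_+<\infty$. Take $m=k$, $a'=0$ and any $0<a\le1/(2\theta_+)$. Then $\kappa=1$.

**General diffuse walls in any $C^1$ domain.** If $\alpha\equiv1$, then (W3) holds whatever the value of $\kappa$. One example is $k=M_{\theta(x)}(v-U(x))$, with any bounded tangential wall velocity $U$. Another is the Cercignani–Lampis kernel

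$$k=c(x)\exp\Big(-\frac{|v_\parallel-(1-r_\parallel)u_\parallel|^2}{2\theta r_\parallel(2-r_\parallel)}-\frac{v_\perp^2+(1-r_\perp)u_\perp^2}{2\theta r_\perp}\Big)\,I_0\Big(\frac{\sqrt{1-r_\perp}\,v_\perp u_\perp}{\theta r_\perp}\Big),$$

with any $r_\perp\in(0,1]$ and $r_\parallel\in(0,2)$, and normalizing factor $c(x)$. To check this one, put $q_0=\max(|1-r_\parallel|,\sqrt{1-r_\perp})<1$ and $z=(|v|-q_0|u|)_+$. The bounds $1\le I_0(s)\le e^{|s|}$ give (W1) and $k\le Ce^{-cz^2}$. By convexity, $|v|^2\le q_0|u|^2+z^2/(1-q_0)$. Hence (W2) holds for all small $a$, with $a'=q_0a$.

Write $\mu(v)=e^{-a|v|^2}$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. We use the norms

$$\|f\|=\|f/\mu\|_{L^\infty(\mathcal O)},\qquad \|f\|_1=\|f\|_{L^1(\mathcal O)},\qquad \|f\|_{\infty,1}=\operatorname*{ess\,sup}_x\int|f|\,dv .$$

Let $\mathcal P=\{f\ge0:\int_{\mathcal O}f=1,\ \|f\|<\infty\}$. A *solution* is a distributional solution with $\|f(t)\|$ bounded on bounded time intervals. It is Lipschitz along almost every characteristic. It is therefore continuous in time with values in $L^1$, and it has traces on $\Gamma_\pm$ that obey the same bound. Condition (2) is imposed on these traces.

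### 1.2 Results

**Theorem 1 (nonlinear stability).** *Let $d=3$. There are $\varepsilon_0,\delta,\nu_0,C>0$, depending only on $\Omega$, the wall law and the collision kernel, such that the following hold for $0\le\varepsilon\le\varepsilon_0$.*

*(i) Problem (1)–(2) has a steady solution $F_\varepsilon\in\mathcal P$ with $\|F_\varepsilon\|\le C$ and $|F_\varepsilon-F_0|\le C\varepsilon(1+|v|^{-1})\mu$. The number*

$$\lambda_\varepsilon:=\varepsilon\operatorname*{ess\,inf}_{x\in\Omega}\int|u|^\gamma F_\varepsilon(x,u)\,du$$

*satisfies $|\lambda_\varepsilon-\nu_0\varepsilon|\le C\varepsilon^2$ and is positive for $\varepsilon>0$.*

*(ii) Every $f_{\rm in}\in\mathcal P$ with $\varepsilon\|f_{\rm in}\|\le\delta$ generates a unique global solution $f$. It is nonnegative, and for all $t\ge0$*

$$\|f(t)-F_\varepsilon\|+(1+t)^3\,\|f(t)-F_\varepsilon\|_{\infty,1}\le C\,e^{-\lambda_\varepsilon t}\,\|f_{\rm in}-F_\varepsilon\|.$$

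*In particular, $F_\varepsilon$ is the only steady solution $F\in\mathcal P$ with $\varepsilon\|F\|\le\delta$.*

Any given datum in $\mathcal P$ is covered once the Knudsen number is large enough. Equivalently, after rescaling $f$, at a fixed Knudsen number every nonnegative datum of small norm converges to a steady state. This is a counterpart, in a closed vessel, of the near-vacuum theorem of Illner and Shinbrot [IS].

**Theorem 2 (the rate is exact).** *There is a constant $C'$ with the following property. In Theorem 1(ii), suppose that for some $r_0\in(0,1]$*

$$\operatorname*{ess\,inf}_{x\in\Omega,\ |v|<r_0}|f_{\rm in}-F_\varepsilon|>C'\varepsilon\,\|f_{\rm in}\|\,\|f_{\rm in}-F_\varepsilon\|.\tag{3}$$

*Then*
$$\limsup_{t\to\infty}\ \frac1t\log\|f(t)-F_\varepsilon\|_{\infty,1}=-\lambda_\varepsilon .$$
*If moreover $\varepsilon\int|u|^\gamma F_\varepsilon\,du$ does not depend on $x$, as for isothermal Maxwell walls, then $\|f(t)-F_\varepsilon\|_1\asymp t^{-3}e^{-\lambda_\varepsilon t}$ as $t\to\infty$.*

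Condition (3) is open, and for small $\varepsilon$ it holds for data arbitrarily close to $F_\varepsilon$. Indeed, take $f_{\rm in}=(1-s)F_\varepsilon+s\phi$ with $0<s\le1$, where $\phi$ is the normalized indicator of $\Omega\times\{|v|<r_0\}$. Fix $r_0$ so small that $\phi\ge2\sup_\varepsilon\|F_\varepsilon\|$ on its support.

For the last theorem, launch a molecule from $x\in\Omega$ in direction $\omega$. At each wall point $y$ it is stopped with probability $\alpha(y)$ and reflected specularly otherwise. Let $\Lambda(x,\omega)$ be $1/d$ times the expected $d$-th power of the distance it travels.

**Theorem 3 (collisionless gas).** *Let $d\ge2$ and $\varepsilon=0$. There is a unique steady solution $F_0\in\mathcal P$, and every solution with $f_{\rm in}\in\mathcal P$ satisfies*
$$\|f(t)-F_0\|_{\infty,1}\le C(1+t)^{-d}\|f_{\rm in}-F_0\|.$$
*If $(f_{\rm in}-F_0)(x,s\omega)\to h_0(x,\omega)$ as $s\downarrow0$, for almost every $(x,\omega)$, then*
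$$\lim_{t\to\infty}t^d\,\|f(t)-F_0\|_1=\int_{\Omega\times S^{d-1}}|h_0|\Lambda+\Big|\int_{\Omega\times S^{d-1}}h_0\Lambda\Big|.$$

### 1.3 Previous work and what is new

**The nonlinear problem.** Esposito, Guo, Kim and Marra [EGKM] proved existence, local uniqueness and exponential stability of the steady state at any fixed Knudsen number. They assume that the wall temperature is nearly constant and that the datum is near a Maxwellian. Under assumptions of the same kind, their theory has been extended to soft potentials [DHWZ] and to Maxwell walls [Me]. For Cercignani–Lampis walls, Chen [Ch] obtains global solutions when both accommodation coefficients are near 1, and leaves the general case open.

Large Knudsen numbers were treated by Kuo, Liu and Tsai [KLT2] and by Kuo [Ku]. They work in spherically symmetric domains, again with small temperature variation and small perturbations. The exponent in [Ku] is strictly below the minimal collision frequency.

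Without small temperature variation, the known results are of a different kind:

* Weak steady solutions exist in a slab [AN], and for the BGK model on an interval [EM]. Their stability is not proved there.
* Maslova [Ma] studied the solvability of stationary problems at large Knudsen number. We claim no priority for the bare existence of a steady state in this regime.
* Evans and Pilakoutas [EP] recently proved nonlinear stability for a weakly self-colliding gas on the torus, coupled at every point to a heat bath of arbitrary temperature. There the bath supplies a spectral gap. Walls supply none: the collisionless spectrum contains the whole imaginary axis [LM1].

To my knowledge, Theorem 1 is the first stability theorem for the nonlinear Boltzmann equation in a closed vessel with arbitrarily large temperature differences. The same applies to arbitrarily large wall speeds and to arbitrary Cercignani–Lampis coefficients. Theorem 2 identifies the exact exponent. The Knudsen number must be large, depending on the vessel. Large temperature differences at arbitrary Knudsen number are not treated here.

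**The collisionless problem.** The rate $t^{-d}$ was known in balls [KLT1], and lower bounds go back to Aoki and Golse [AG]. In general smooth domains the best bounds were:

* $t^{-d}\log^{d+1}t$ in $L^1$, by Bernou [B1] (see also [BF], and [B2] for Cercignani–Lampis walls);
* $t^{-3+\eta}$, uniformly in $x$, for strictly convex domains in $\mathbb R^3$, by Jin and Kim [JK].

For Maxwellian walls, the sequel [LM2] to [LM1] gives $o(t^{1-d})$. The $L^1$ results allow unbounded data, and [LM1, LM2] allow kernels and velocity measures outside our hypotheses. Theorem 3 removes the loss in the rate, needs no smoothness, and computes the leading constant.

### 1.4 Method

Molecules of speed $\lesssim1/t$ have barely met the wall by time $t$. Over long times, collisions are never a small perturbation for them. We therefore estimate the solution against a time-dependent profile $\Psi(t,v)$, which is of order one on these molecules and of order $t^{-d}$ on fast ones. The main estimate, Proposition 7, shows that the walls propagate this profile without loss. In dimension three the gain part of the linearized collision operator maps $\Psi$ to a source that is integrable in time, even at $v=0$. This lets us factor out $e^{-\lambda_\varepsilon t}$ exactly.

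Several ingredients have precedents. Doeblin bounds for this problem appear in [B1], and for the associated random walk on the boundary in [CPSV]. The passage from $L^1$ to $L^\infty$ is in the spirit of [Gu, JK]. In linear neutron transport, the minimal collision frequency is known to govern the decay in small bodies; this is the Corngold limit, see [AM].

Below, $C$ and $c$ depend only on the vessel and the collision kernel unless stated otherwise. Pointwise statements hold almost everywhere.

## 2. Trajectories and the linear problem

Call a boundary point *regular* if $\partial\Omega$ has a tangent plane there. Let $d\xi=|v\cdot n|\,dS\,dv$ on $\Gamma_\pm$. The area formula, applied to orthogonal projections of $\partial\Omega$, gives three standard facts:

* almost every line meets $\partial\Omega$ in finitely many points, all regular and transversal;
* $dx\,dv=d\xi\,ds$, where $s$ is the flight time along a chord;
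* the map from one end of a chord to the other preserves $d\xi$.

By Poincaré recurrence, the specular billiard is then defined for all times from almost every point of $\mathcal O$ and of $\Gamma_+$. It preserves $dx\,dv$.

Let $Z_s(x,v)$ be the billiard trajectory run backward for time $s$. It meets the wall at times $0<t_1<t_2<\dots$, at points $x_1,x_2,\dots$ that depend only on $x$ and $v/|v|$. Let $v_i$ be the velocity on the $i$-th segment. Thus $v_1=v$, $|v_i|=|v|$ and $(x_i,v_i)\in\Gamma_-$. The facts above give, for $\phi\ge0$,

$$\int_{\mathcal O}\sum_{i\ge1}\phi(t_i,x_i,v_i)\,dx\,dv=\int_0^\infty\!\!\int_{\Gamma_-}\phi(s,y,u)\,d\xi\,ds.\tag{4}$$

For regular $x\ne y$, define the bounded symmetric kernel
$$G(x,y)=|(x-y)\cdot n(x)|\,|(x-y)\cdot n(y)|\ \mathbf 1\{\text{the open segment from $x$ to $y$ lies in }\Omega\}.$$
Now apply the area formula to the radial projection from any $x\in\partial\Omega$. It shows that almost every ray from $x$ meets $\partial\Omega\setminus\{x\}$ only at regular points, and transversally. If $x$ is regular, the substitution $u=(x-y)/s$ gives

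$$\int_{u\cdot n>0}\phi(t_1,x_1)\,u\cdot n\,du=\int_{\partial\Omega}\int_0^\infty\phi(s,y)\,G(x,y)\,s^{-d-2}\,ds\,dS(y).\tag{5}$$

Define
$$\pi_i=\alpha(x_i)\prod_{l<i}(1-\alpha(x_l)),\qquad A(s)=\prod_{t_i\le s}(1-\alpha(x_i))=\sum_{t_i>s}\pi_i .$$
Then $\sum_i\pi_i=1$. Since $t_i|v|\le iD$, we have, with $c_0=\alpha_0/D$,

$$A(s)\le Ce^{-c_0s|v|},\qquad \pi_i\le Ce^{-c_0t_i|v|}.\tag{6}$$

Put $p(u)=e^{a'|u|^2}$. For a Borel function $\phi\ge0$ on $(0,\infty)\times\partial\Omega$, let
$$W\phi(x)=\int_{u\cdot n>0}p(u)\sum_i\pi_i\,m(x_i,|u|)\,\phi(t_i,x_i)\,u\cdot n\,du .$$
We claim that

$$W\phi(x)\le q\sup\phi+C\int_0^\infty\!\!\int_{\partial\Omega}(1+s)^{-d-2}\phi(s,y)\,dS(y)\,ds.\tag{7}$$

The part with $i=1$ and $|x-x_1|\ge\rho$ is bounded by the last term. This follows from (5), because there $p\,m\le Ce^{-(a-a')\rho^2/s^2}$. The remaining weights $\pi_i$ sum to at most $1-\alpha_0\mathbf 1_{\{\ell\ge\rho\}}$ and do not depend on $|u|$. Integrating first in $|u|$ bounds their contribution by $\kappa(1-\alpha_0\beta(\rho))\sup\phi$. This proves (7).

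Consider the linear problem

$$\partial_tg+v\cdot\nabla_xg+\sigma g=\Phi,\qquad g(0)=g_0,\qquad g\text{ satisfies (2)},\tag{8}$$

where $0\le\sigma(t,x,v)\le\text{const}\cdot\langle v\rangle$ and $|\Phi|\le\text{const}\cdot\langle v\rangle\mu$. Let $E(s)=\exp(-\int_0^s\sigma(t-s',Z_{s'})\,ds')\le1$. Integration along backward trajectories gives, on $\mathcal O$ and on $\Gamma_+$,

$$\begin{gathered}g=g^{\rm in}+g^{\rm w},\qquad g^{\rm in}=A(t)E(t)\,g_0(Z_t)+\int_0^tA(s)E(s)\,\Phi(t-s,Z_s)\,ds,\\ g^{\rm w}=\sum_{t_i<t}\pi_iE(t_i)\,Kg(t-t_i,x_i,v_i).\end{gathered}\tag{9}$$

By measure preservation, this formula is insensitive to changes on null sets. We use representatives that satisfy their bounds everywhere. By (W2),

$$|Kg(t,x,v)|\le m(x,|v|)\,j(t,x),\qquad j(t,x):=\int_{u\cdot n>0}p(u)\,|g(t,x,u)|\,u\cdot n\,du.\tag{10}$$

**Lemma 4.** *If $|g_0|\le H\mu$ and $|\Phi|\le H\langle v\rangle\mu$, then (8) has a unique solution. It satisfies $\sup_{t\le T}\|g(t)\|\le C_TH$, with $C_T$ independent of $\sigma$. It is nonnegative if $g_0$ and $\Phi$ are. Moreover,*
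$$\frac d{dt}\int_{\mathcal O}g=\int_{\mathcal O}(\Phi-\sigma g),\qquad \|g(t)\|_1\le\|g_0\|_1+\int_0^t\|\Phi(s)\|_1\,ds.$$

*Proof.* By (6), $|g^{\rm in}|\le C(1+T)H\mu$ on $[0,T]$. Replace $Kg$ in (9) by an unknown function $w$ on $(0,T)\times\Gamma_-$, and call the result $g[w]$. Solutions of (8) correspond to fixed points of $w\mapsto Kg[w]$.

In the norm $\|w/m\|_\infty$, this affine map has Lipschitz constant at most $q+CT$. This follows from (10) and from (7) with $\phi=\mathbf 1_{\{s<T\}}$. So it is a contraction for a small fixed $T$. It preserves nonnegativity when the data are nonnegative. Iterating in time gives the first three assertions.

The last two follow by integrating the equations for $g$ and $|g|$ along chords. Indeed, (2) gives $\int_{\Gamma_-}g\,d\xi=\int_{\Gamma_+}g\,d\xi$ and $\int_{\Gamma_-}|g|\,d\xi\le\int_{\Gamma_+}|g|\,d\xi$. ∎

Let $S(t)$ be the solution semigroup for $\sigma=\Phi=0$.

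## 3. A Doeblin estimate in Lipschitz domains

Let $G^{(l)}$ denote the $l$-th iterated kernel of $G$ with respect to $dS$.

**Lemma 5.** *There are $l_0$ and $c>0$ such that $\sum_{l=1}^{l_0}G^{(l)}\ge c$ almost everywhere on $\partial\Omega\times\partial\Omega$.*

*Proof.* **Local step.** Fix $x_0\in\partial\Omega$. The Lipschitz graph property provides an open cap of directions $\omega$ and numbers $s_0,c>0$ with the following property. For all $x\in\partial\Omega$ near $x_0$ and all $\omega$ in the cap, $x+s\omega\in\Omega$ for $0<s\le s_0$. If $x$ is regular, then also $|\omega\cdot n(x)|\ge c$.

For almost every $\omega$ in the cap, the ray from $x_0$ first meets the wall at a regular point $y$, transversally. These points $y$ do not form a null set, since their radial projection does not.

Fix such a $y$. For all $x\in\partial\Omega$ close enough to $x_0$, the open segment from $x$ to $y$ lies in $\Omega$. Near $x$ this follows from the choice of the cap, near $y$ from transversality, and in between from compactness. Hence $y$ belongs to one of the measurable sets
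$$Y_N=\{y:\ G(x,y)\ge1/N\text{ for a.e. }x\in\partial\Omega\cap B(x_0,1/N)\}.$$
Some $Y_N$ therefore has positive measure. By symmetry of $G$, the kernel $G^{(2)}$ is bounded below on $U\times U$, where $U=\partial\Omega\cap B(x_0,1/N)$.

**Global step.** Cover $\partial\Omega$ by finitely many such sets $U_i$. Write $i\sim i'$ if some $G^{(l)}$ has a positive essential lower bound on $U_i\times U_{i'}$. This is an equivalence relation. It holds if $U_i\cap U_{i'}\neq\emptyset$ (use $G^{(4)}$). It also holds if $\iint_{U_i\times U_{i'}}G>0$ (use $G^{(5)}$). It suffices to show that there is only one class.

Otherwise $\partial\Omega$ is the disjoint union of two nonempty compact sets $\Sigma,\Sigma'$, with $G=0$ almost everywhere on $\Sigma\times\Sigma'$. Since $\Omega$ is connected, some $z\in\Omega$ is equidistant from $\Sigma$ and $\Sigma'$. The largest open ball in $\Omega$ centred at $z$ touches them at points $x$ and $y$. The open segment from $x$ to $y$ thus lies in $\Omega$.

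Choose small open balls in $\mathbb R^d\setminus\overline\Omega$, one very close to $x$ and one very close to $y$. Every line through both balls contains a chord of $\Omega$ with one end near $x$ and the other near $y$. These ends lie in $\Sigma$ and $\Sigma'$ respectively. Such lines form a set of positive measure, so $\iint_{\Sigma\times\Sigma'}G>0$ by (5). This is a contradiction. ∎

For $R\ge2$, let $\mathcal O_R=\Omega\times\{1/R\le|v|\le R\}$ and $\mathcal O_R^c=\mathcal O\setminus\mathcal O_R$.

**Lemma 6.** *For each $R\ge2$ there are $T,c_R>0$ and $\chi\in(0,1)$ such that, whenever $\|h\|<\infty$,*

$$S(T)h\ge c_R\,\mathbf 1_{\{1/2\le|v|\le1\}}\int_{\mathcal O_R}h\qquad\text{if }h\ge0,\tag{11}$$

$$\|S(T)h\|_1\le(1-\chi)\|h\|_1+2\chi\int_{\mathcal O_R^c}|h|\qquad\text{if }\int_{\mathcal O} h=0.\tag{12}$$

*Proof.* In this proof $c$ may depend on $R$. Let $h\ge0$ and $g(t)=S(t)h$. Put
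$$J(t,x)=\int_{u\cdot n>0,\ |u|\le R}g\,u\cdot n\,du\quad(t>0),\qquad J=0\quad(t<0).$$
Every molecule in $\mathcal O_R$ reaches the wall by time $DR$. Hence $\int_0^{DR}\int_{\partial\Omega}J\ge\int_{\mathcal O_R}h$.

By (W1), $g\ge cJ$ on $\Gamma_-\cap\{|v|\le1\}$. Let $\varphi(s)=s^{-d-2}\mathbf 1_{\{s>D\}}$. Then (5) gives
$$J(t,x)\ge c\iint G(x,y)\,\varphi(t-s)\,J(s,y)\,ds\,dS(y).$$
By iteration, the same inequality holds with the kernel $c^lG^{(l)}\varphi^{*l}$. For $l\le l_0$, the convolution power $\varphi^{*l}$ is positive and continuous on $[(l_0+1)D,\infty)$.

Take $T=(R+l_0+3)D$. Summing over $l$ and using Lemma 5, we get $J\ge c\int_{\mathcal O_R}h$ on $[T-2D,T]\times\partial\Omega$. If $1/2\le|v|\le1$, then $t_1\le2D$, and (11) follows.

For (12), let $\phi=c_R\mathbf 1_{\{1/2\le|v|\le1\}}$ and $\chi=\int_{\mathcal O}\phi$. Decrease $c_R$ so that $\chi<1$. Put
$$s=\min_\pm\int_{\mathcal O_R}h_\pm\ \ge\ \tfrac12\|h\|_1-\int_{\mathcal O_R^c}|h|.$$
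Both functions $S(T)h_\pm-s\phi$ are nonnegative, and their difference is $S(T)h$. Hence $\|S(T)h\|_1\le\|h\|_1-2\chi s$. ∎

## 4. The main linear estimate

Write $\tau=1+t$ and $r=r(t,v)=\min(1,|v|+1/\tau)$. Define

$$\Psi(t,v)=\tau^{-d}r^{1-d}+(\tau r)^{-d-1},\qquad \Theta(t,v)=|v|\,\Psi(t,v)+\tau^{-d}r^{2-d}.$$

We have $1\le\tau r\le2+t|v|$, and $r\ge\max(|v|,1/\tau)$ when $|v|\le1$. It follows that

$$\tau^{-d}\le\Psi\le2,\qquad e^{-ct|v|}\le C_c\Psi,\qquad \Theta\le\min\{(1+|v|)\Psi,\ 2|v|+\tau^{-2}\},\tag{13}$$

$$\int_{|v|\le1}\Psi\,dv\le C\tau^{-d},\qquad \Psi\le2\tau^{-d}\quad\text{for }|v|\ge1.\tag{14}$$

We also have

$$\int_0^te^{-c_0s|v|}\,\Theta(t-s,v)\,ds\le C\,\Psi(t,v).\tag{15}$$

To see this, split the integral at $t/2$. For $s\le t/2$ we have $\Theta(t-s,v)\le C\Theta(t,v)$, while $\int_0^te^{-c_0s|v|}ds\le C\min(1/|v|,1/r)$. This part is therefore at most $C\Psi$. For $s\ge t/2$, the last bound in (13) gives a contribution of at most $Ce^{-c_0t|v|/2}\le C\Psi$.

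**Proposition 7.** *There are $\delta_0,C_*>0$ with the following property. Let $g$ solve (8) on $[0,T^*]$, where $T^*<\infty$. Suppose that*
$$0\le\sigma\le\delta_0,\qquad |g_0|\le H\mu,\qquad|\Phi|\le H\mu\Theta,\qquad\int_{\mathcal O}g(t)=0\ \text{ for all }t.$$
*Then on $[0,T^*]$, for every $R\ge2$,*
$$|g|\le C_*H\mu\Psi,\qquad j\le C_*H\tau^{-d},\qquad\int_{\mathcal O_R^c}|g^{\rm w}(t)|\le\frac{C_*H}R\,\tau^{-d}.$$
*The constants do not depend on $T^*$.*

*Proof.* Consider the finite quantities
$$N_{\rm b}=\operatorname*{ess\,sup}_{t\le T^*,\ x\in\partial\Omega}\tau^dj(t,x),\qquad N_1=\sup_{t\le T^*}\tau^d\|g(t)\|_1 .$$
By (13) and (14), $\|\Phi(t)\|_1\le CH\tau^{-d}$. By Lemma 4, $|g|\le C_{t_*}H\mu$ on any fixed interval $[0,t_*]$.

**Step 1: the wall flux controls the interior.** By (6), (13) and (15), $|g^{\rm in}|\le CH\mu\Psi$. Splitting the sum in (9) at $t_i=t/2$ gives $|g^{\rm w}|\le CN_{\rm b}\,\mu\,(\tau^{-d}+A(t/2))$. Thus

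$$|g|\le C(H+N_{\rm b})\,\mu\Psi\qquad\text{on $\mathcal O$ and on }\Gamma_+.\tag{16}$$

Next, (4), (6) and (10) give
$$\int_{\mathcal O_R^c}|g^{\rm w}(t)|\le CN_{\rm b}\int_0^t(1+t-s)^{-d}\int_{|v|\notin[1/R,R]}|v|\,\mu\,e^{-c_0s|v|}\,dv\,ds.$$
The inner integral is at most $C\min(R^{-d-1},(1+s)^{-d-1})\le CR^{-1}(1+s)^{-d}$. Since $d\ge2$, we obtain

$$\int_{\mathcal O_R^c}|g^{\rm w}(t)|\le\frac{CN_{\rm b}}R\,\tau^{-d},\tag{17}$$

with $C$ independent of $R$.

**Step 2: the $L^1$ norm controls the wall flux.** By (9), (10) and (14),
$$j(t,x)\le CH\tau^{-d}+W\phi_t(x),\qquad \phi_t(s,y)=j(t-s,y)\,\mathbf 1_{\{s<t\}}.$$
Fix $\eta\in(0,\frac12)$ with $q(1-\eta)^{-d}<1$. Let $N_2$ be the supremum of $(1+\inf I)^d\int_I\int_{\partial\Omega}j$ over intervals $I\subset[0,T^*]$ of length at most 1.

The part $s>\eta t$ of $\phi_t$ contributes at most
$$CN_{\rm b}\int p\,\mu\,|u|\,e^{-c_0\eta t|u|}\,du\le CN_{\rm b}\,\tau^{-d-1}.$$
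Applying (7) to the part $s\le\eta t$, we get
$$\tau^dj(t,x)\le CH+\big[q(1-\eta)^{-d}+C/\tau\big]N_{\rm b}+CN_2 .$$
Beyond a fixed time $t_*$, the bracket is at most a constant less than 1. Up to time $t_*$ we use Lemma 4. Therefore $N_{\rm b}\le C(H+N_2)$.

To bound $N_2$, let $\Gamma^\zeta=\{(x,u)\in\Gamma_+:\ell(x,u/|u|)\ge\zeta,\ |u|\le1/\zeta\}$. On this set $t_1\ge\zeta^2$. Let $I$ be an interval of length at most $\zeta^2$ with left endpoint $s$. Tracing back to time $s$ along a single chord gives
$$\int_I\int_{\Gamma^\zeta}|g|\,d\xi\,dt\le\|g(s)\|_1+\int_I\|\Phi\|_1\,dt .$$
For the rest of $\Gamma_+$ we use (16). The measure of $\{(x,\omega):\ell<\zeta\}$ tends to $0$ with $\zeta$, and $\Psi$ is radial. So (14) gives
$$\int_{\Gamma_+\setminus\Gamma^\zeta}p\,\mu\,\Psi\,d\xi\le o(1)\,\tau^{-d}\qquad(\zeta\to0),$$
uniformly in $t$. Together these yield $N_2\le C_\zeta(N_1+H)+o(1)(H+N_{\rm b})$. Fixing $\zeta$ small, we conclude that

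$$N_{\rm b}\le C(H+N_1).\tag{18}$$

**Step 3: decay in $L^1$.** By (17), (18) and the bound on $g^{\rm in}$, we can fix $R$ so large that
$$\tau^d\int_{\mathcal O_R^c}|g(t)|\le CH+\tfrac18N_1 .$$
Take $T$ and $\chi$ from Lemma 6 for this $R$, and set $\delta_0=\chi/(4T)$. Treating $\Phi-\sigma g$ as a source, Lemma 4 gives
$$\|g(t+T)-S(T)g(t)\|_1\le T(CH+\delta_0N_1)\,\tau^{-d}.$$
Since $g(t)$ has zero mass, (12) now yields
$$\tau^d\|g(t+T)\|_1\le(1-\chi/2)N_1+CH .$$
Beyond a fixed time we have $(\tau+T)^d\le(1+\chi/4)\tau^d$. Earlier times are again covered by Lemma 4. Hence $N_1\le(1-\chi/4)N_1+CH$, that is, $N_1\le CH$. The proposition follows from (18), (16) and (17). ∎

## 5. The collisionless gas: proof of Theorem 3

**The steady state and the upper bound.** Take any $h\in\mathcal P$ and put $g(t)=S(t)(S(1)h-h)$. By Proposition 7, the flux $j$ of $g$ is $O(\tau^{-d})$. For $0\le s<1$ and $N\in\mathbb N$,
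$$S(N+s)h=S(s)h+\sum_{l<N}g(l+s).$$
So the flux of $S(t)h$ is bounded uniformly in time. Then (9) gives $\sup_t\|S(t)h\|<\infty$.

Now apply Proposition 7 to $S(t)(S(s)h-h)$. It gives $\|S(t+s)h-S(t)h\|_1=O(\tau^{-d})$, uniformly in $s\ge0$. Thus $S(t)h$ converges in $L^1$ to some $F_0\in\mathcal P$. The limit is invariant because $S(t)$ is an $L^1$ contraction.

Proposition 7, applied to $S(t)(f_{\rm in}-F_0)$, and (14) give the upper bound in Theorem 3. Uniqueness of $F_0$ follows.

**The leading term.** Let $h=f_{\rm in}-F_0$. Constants may now depend on $\|h\|$. Put
$$S_0(t)h=A(t)\,h(Z_t),\qquad\varrho(t)=\int_{\mathcal O}S_0(t)h,\qquad\psi(t)=S(t)h-S_0(t)h+\varrho(t)F_0 .$$
The operators $S_0(t)$ form a semigroup, and $0\le S_0(t)\le S(t)$ on nonnegative functions. By (6), $\|S_0(t)h\|_1\le C\tau^{-d}$. We claim that $\|\psi(t)\|_1=o(t^{-d})$.

The function $\psi(t)$ has zero mass, and $S(t)h-S_0(t)h$ is the term $g^{\rm w}$ of (9). Proposition 7 and $F_0\le C\mu$ therefore give
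$$\int_{\mathcal O_R^c}|\psi(t)|\le CR^{-1}\tau^{-d},$$
with $C$ independent of $R$. Take $T$ and $\chi$ from Lemma 6. Then
$$\psi(t+T)-S(T)\psi(t)=(S(T)-S_0(T))S_0(t)h+(\varrho(t+T)-\varrho(t))F_0 .$$
The two terms on the right have opposite integrals. By positivity and (6), each has $L^1$ norm at most
$$\|S_0(t)h\|_1-\|S_0(t+T)h\|_1\le\int_t^{t+T}\!\!\int_{\Gamma_+}|S_0(s)h|\,d\xi\,ds\le CT\tau^{-d-1}.$$
By (12), the finite number $L=\limsup_{t\to\infty} t^d\|\psi(t)\|_1$ satisfies $L\le(1-\chi)L+2\chi C/R$. So $L\le2C/R$ for every $R$, and the claim follows. Thus
$$f(t)-F_0=S_0(t)h-\varrho(t)F_0+o(t^{-d})\quad\text{in }L^1 .$$

By (6), the $L^1$ norm of $S_0(t)h$ on $\{|v|>t^{-1/2}\}$ is $o(t^{-d})$. The mass of $F_0$ on $\{|v|\le t^{-1/2}\}$ is $o(1)$. Hence
$$\|f(t)-F_0\|_1=\|S_0(t)h\|_1+|\varrho(t)|+o(t^{-d}).$$
Using invariance of $dx\,dv$, time reversal and the substitution $v=s\omega/t$, we find
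$$t^d\varrho(t)=\int_{\Omega\times S^{d-1}}\int_0^\infty A(s;x,-\omega)\,h(x,s\omega/t)\,s^{d-1}\,ds\,d\omega\,dx .$$
Since $\int_0^\infty A(s;x,-\omega)s^{d-1}ds=\Lambda(x,\omega)$, dominated convergence gives $t^d\varrho(t)\to\int h_0\Lambda$. The same computation with $|h|$ gives $t^d\|S_0(t)h\|_1\to\int|h_0|\Lambda$. ∎

## 6. The Boltzmann equation: proof of Theorem 1

From now on $d=3$.

### 6.1 Collision estimates

We have $\int Q(f,g)\,dv=0$. Conservation of energy and $-1<\gamma\le1$ give

$$Q^+(\mu,\mu)=\mu\,\nu[\mu]\le C\langle v\rangle\mu,\qquad|\nu[f](v)-\nu[f](0)|\le C\|f\|\,|v|.\tag{19}$$

The second bound uses $\sup_v\int|v-u|^{\gamma-1}\mu(u)\,du<\infty$. For $g\ge0$ we also have

$$Q^+(g,\mu)(v)+Q^+(\mu,g)(v)\le C\int\min\Big(1,\frac{\mu(v)}{\mu(z)}\Big)\frac{g(z)}{|v-z|}\,dz.\tag{20}$$

To prove (20), bound $b$ by a constant. The two terms then coincide, by the symmetry $\omega\mapsto-\omega$. Use Carleman's variables $z=v'$ and $\zeta=u'-v\in(z-v)^\perp$. In these variables,
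$$u=z+\zeta,\qquad d\omega\,du=\frac{4\,dz\,d\zeta}{|v-z|\,|v-u|},\qquad|v-u|\ge|\zeta|.$$
So the coefficient of $g(z)/|v-z|$ is at most $C\int_{(z-v)^\perp}|\zeta|^{\gamma-1}\mu(v+\zeta)\,d\zeta$. This integral is bounded by a constant. It is also bounded by $C\mu(v)/\mu(z)$, because $\mu(v+\zeta)\mu(z)=\mu(v)\mu(z+\zeta)$. This proves (20).

Let $f,\tilde f\ge0$ be functions of $(t,x,v)$ with $\|f(t)\|,\|\tilde f(t)\|\le M$. Define
$$\mathcal Lh=Q(h,\tilde f)+Q(f,h)=\mathcal L^+h-\nu[\tilde f]\,h,\qquad \mathcal L^+h=Q^+(h,\tilde f)+Q^+(f,h)-f\,\nu[h].$$
Then
$$Q(f,f)-Q(\tilde f,\tilde f)=\mathcal L(f-\tilde f),\qquad\int\mathcal Lh\,dv=0,\qquad|\mathcal Lh|\le CM\|h\|\langle v\rangle\mu .$$

**Lemma 8.** *If $|h|\le\mu\,\Psi(t,\cdot)$, then $|\mathcal L^+h|\le CM\mu\,\tau^{-3}(\langle v\rangle+r^{-1})\le CM\mu\,\Theta$.*

*Proof.* By (14) and (19), the part of $h$ outside the unit ball contributes at most $CM\tau^{-3}\langle v\rangle\mu$.

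For the part inside the unit ball, use (20) and $|v-z|^\gamma\le|v-z|^{-1}+2\langle v\rangle$. In view of (14), it remains to show that $\int_{|z|\le1}\Psi(t,z)|v-z|^{-1}dz\le C\tau^{-3}/r$. Since $\Psi$ is radial, Newton's theorem gives
$$\int_{|z|\le1}\frac{\Psi(t,z)}{|v-z|}\,dz=\int_{|z|\le1}\frac{\Psi(t,z)}{\max(|v|,|z|)}\,dz .$$
By (14), this is at most $C\tau^{-3}/|v|$. It is also at most
$$\tau\int_{|z|\le1}\Psi\,dz+2\int_{|z|\le1/\tau}\frac{dz}{|z|}\le C\tau^{-2}.$$
Finally, $\min(1/|v|,\tau)\le2/r$. ∎

**Proposition 9.** *There are $\delta_1,C_1>0$ with the following property. Suppose that $\varepsilon M\le\delta_1$, and that $\lambda$ is a constant with $0\le\lambda\le\varepsilon\,\nu[\tilde f](t,x,0)$ almost everywhere. Let $h$ solve $\partial_th+v\cdot\nabla_xh=\varepsilon\mathcal Lh$ and (2), with $\int_{\mathcal O} h(0)=0$. Then*
$$|h(t,x,v)|\le C_1\|h(0)\|\,e^{-\lambda t}\mu(v)\Psi(t,v).$$

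*Proof.* The function $g=e^{\lambda t}h$ has zero mass at all times. It solves (8) with
$$\sigma=\varepsilon\nu[\tilde f](t,x,0)-\lambda,\qquad\Phi=\varepsilon\mathcal L^+g-\varepsilon\big(\nu[\tilde f](t,x,v)-\nu[\tilde f](t,x,0)\big)g .$$
For small $\delta_1$ we have $0\le\sigma\le C\varepsilon M\le\delta_0$. On a bounded time interval, $N=\operatorname{ess\,sup}|g|/(\mu\Psi)$ is finite. Lemma 8 and (19) give $|\Phi|\le C\varepsilon MN\mu\Theta$. Proposition 7 then yields
$$N\le C_*\big(\|h(0)\|+C\delta_1N\big).$$
For small $\delta_1$, this gives $N\le2C_*\|h(0)\|$. ∎

We decrease $\delta_1$ so that, by Lemma 4, the term $\varepsilon\mathcal Lh$ is a perturbation with Lipschitz constant at most $1/2$ on unit time intervals. The equation of Proposition 9 is then uniquely solvable. This remains true with an additional source bounded by a multiple of $\langle v\rangle\mu$.

### 6.2 Local theory

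**Lemma 10.** *There are $\delta_2,C_2>0$ such that every $f_{\rm in}\ge0$ with $\varepsilon\|f_{\rm in}\|\le\delta_2$ generates a nonnegative solution of (1)–(2) on $[0,1]$ with $\|f(t)\|\le C_2\|f_{\rm in}\|$. Solutions conserve mass and are unique. Among solutions with a common bound on $[0,T]$, the value $f(t)$ depends continuously on $f(0)$ in $L^1$.*

*Proof.* Given $f\ge0$, solve (8) with $g_0=f_{\rm in}$, $\sigma=\varepsilon\nu[f]$ and $\Phi=\varepsilon Q^+(f,f)$. Take $C_2$ to be twice the constant of Lemma 4 for $T=1$. By Lemma 4 and (19), for small $\delta_2$ this map preserves the set $\{f\ge0:\sup_{t\le1}\|f(t)\|\le C_2\|f_{\rm in}\|\}$. Applying Lemma 4 to the difference of two images shows that its Lipschitz constant there is at most $C\delta_2$. This gives existence. Mass is conserved by Lemma 4.

Let $h$ be the difference of two solutions with a common bound on $[0,T]$, and allow $C$ to depend on this bound and on $T$. For every $R\ge1$, the source in the equation for $h$ has $L^1$ norm at most
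$$C\|\langle v\rangle h\|_1\le CR\|h\|_1+Ce^{-aR^2/2}.$$
Gronwall's lemma gives $\|h(t)\|_1\le e^{CR}\big(\|h(0)\|_1+Ce^{-aR^2/2}\big)$. Since $R$ is arbitrary, uniqueness and continuity follow. ∎

### 6.3 The steady state

The case $\varepsilon=0$ is covered by Section 5 and Proposition 7, so let $0<\varepsilon\le1$. Applying (11) to $F_0=S(T)F_0$, with $R$ large, shows that
$$\nu_0:=\operatorname*{ess\,inf}_x\nu[F_0](x,0)>0 .$$
Let $f$ be the solution of (1)–(2) with $f(0)=F_0$. We show by induction on $N$ that $f$ exists on $[0,N]$ and satisfies $\|f(t)\|\le B$ there. The constant $B\ge\|F_0\|$ is fixed below. We then take $\varepsilon_0$ so small that $\varepsilon_0B\le\delta_2$ and $\varepsilon_0C_2B\le\delta_1$.

Assume the claim for $N$. By Lemma 10, $f$ extends to $[0,N+1]$ with bound $M=C_2B$. With $\tilde f=F_0$, the difference $h=f-F_0$ solves
$$\partial_th+v\cdot\nabla_xh=\varepsilon\mathcal Lh+\varepsilon Q(F_0,F_0),\qquad h(0)=0 .$$
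Write $h=\sum_{l=0}^Nh_l$. Here $h_l$ solves the same linear problem with the source $\varepsilon Q(F_0,F_0)$ switched on only during $[l,l+1]$.

Each $h_l$ has zero mass and vanishes before time $l$. On $[l,l+1]$ it satisfies $\|h_l(t)\|\le C\varepsilon$. After time $l+1$ we apply Proposition 9 with $\lambda=\varepsilon\nu_0$. This gives
$$|h(t)|\le C\varepsilon\mu\Big(1+\sum_{0\le l\le t-1}e^{-\varepsilon\nu_0(t-l-1)}\,\Psi(t-l-1,v)\Big).$$
Since $\Psi\le2$, the sum is at most $C/\varepsilon$. We also have $\Psi\le2(\tau r)^{-2}$ and $\tau r\ge\max(1,t\min(1,|v|))$. So the sum is also at most $C(1+|v|^{-1})$. Therefore

$$|f(t)-F_0|\le C_3\min\{1,\ \varepsilon(1+|v|^{-1})\}\,\mu,\tag{21}$$

where $C_3$ is independent of $B$, $N$ and $\varepsilon$. The choice $B=\|F_0\|+C_3$ closes the induction.

Next apply Proposition 9, with $\lambda=0$, to the difference $f(t+s)-f(t)$. It gives $\|f(t+s)-f(t)\|_1\le C\tau^{-3}$, uniformly in $s\ge0$. Hence $f(t)$ converges in $L^1$ to some $F_\varepsilon\in\mathcal P$, which also satisfies (21). By the continuity statement in Lemma 10, the solution starting from $F_\varepsilon$ equals $\lim_{s\to\infty}f(s+t)=F_\varepsilon$. So $F_\varepsilon$ is steady.

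Since $|u|^{\gamma-1}$ is locally integrable, (21) gives $|\nu[F_\varepsilon](x,0)-\nu[F_0](x,0)|\le C\varepsilon$. After decreasing $\varepsilon_0$, this proves (i).

### 6.4 Global existence and convergence

Let $f_{\rm in}\in\mathcal P$. Unit mass forces $\|f_{\rm in}\|\ge c$. Hence
$$B':=\|F_\varepsilon\|+2C_1\|f_{\rm in}-F_\varepsilon\|\le C\|f_{\rm in}\|.$$
We may assume $C_1\ge1$, so that $\|f_{\rm in}\|\le B'$. Choose $\delta$ so that $\varepsilon\|f_{\rm in}\|\le\delta$ implies both $\varepsilon B'\le\delta_2$ and $\varepsilon C_2B'\le\delta_1$.

Suppose that the solution exists on $[0,N]$ with $\|f(t)\|\le B'$. By Lemma 10, it extends to $[0,N+1]$ with bound $C_2B'$. Proposition 9, with $\tilde f=F_\varepsilon$ and $\lambda=\lambda_\varepsilon$, gives on that interval

$$|f(t)-F_\varepsilon|\le C_1\|f_{\rm in}-F_\varepsilon\|\,e^{-\lambda_\varepsilon t}\,\mu\Psi.\tag{22}$$

Since $\Psi\le2$, this restores the bound $B'$ on $[0,N+1]$. The solution is therefore global, and (22) holds for all $t$. Together with (13) and (14), it gives the estimate in (ii). Finally, decrease $\varepsilon_0$ so that $\varepsilon_0B\le\delta$. Then $F_\varepsilon$ itself lies in the uniqueness class. ∎

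**Remark (hard spheres and Maxwell walls).** For Maxwell walls, $F_0$ is given by the classical formula $F_0=J_0\sum_i\pi_iM_{\theta(x_i)}(v)$ (see [So]). The constant $J_0$ is fixed by the mass. Integrating first in $|v|$ shows that the outgoing flux equals $J_0$ at almost every wall point, which verifies (2). The same integration gives $\int|u|F_0(x,u)\,du=4J_0$ for almost every $x$. For hard spheres, therefore,
$$\lambda_\varepsilon=4J_0\,\varepsilon+O(\varepsilon^2),$$
whatever the shape, accommodation coefficient and temperature of the vessel.

## 7. Exactness of the rate: proof of Theorem 2

Put $g=e^{\lambda_\varepsilon t}(f-F_\varepsilon)$ and $\tilde f=F_\varepsilon$. Define
$$X(t)=\operatorname*{ess\,sup}_{x\in\Omega,\ |v|\le1}\varepsilon|\mathcal L^+g(t)|.$$
By (22) and Lemma 8,
$$X(t)\le C'\varepsilon\|f_{\rm in}\|\,\|g(0)\|\,\tau^{-2}.$$
This defines the constant $C'$ of the theorem. Let $m_0$ be the left side of (3). Then $\int_0^\infty X\,dt<m_0$. From here on, constants may depend on the solution.

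Let $\sigma(x)=\varepsilon\nu[F_\varepsilon](x,0)-\lambda_\varepsilon$. This function has essential infimum $0$. Suppose that $|v|<r_0$ and that the segment from $x$ to $x+tv$ lies in $\Omega$. Integrating the equation for $g$ along this segment gives

$$e^{I(t)}\,|g(t,x+tv,v)|\ge m_0-\int_0^te^{I(s)}X(s)\,ds,\tag{23}$$

where, by (19),
$$I(s):=\int_0^s\big(\varepsilon\nu[F_\varepsilon](x+s'v,v)-\lambda_\varepsilon\big)\,ds'\le\int_0^s\sigma(x+s'v)\,ds'+C|v|s .$$

**The case $\sigma=0$.** Choose a small $s_0>0$ with $e^{Cs_0}\int_0^\infty X<m_0$. For large $t$, (23) bounds $|g(t,x+tv,v)|$ below by a positive constant whenever $\operatorname{dist}(x,\partial\Omega)>s_0$ and $|v|\le s_0/t$. These points form a set of measure $ct^{-3}$, and the map $(x,v)\mapsto(x+tv,v)$ preserves measure. So $\|g(t)\|_1\ge ct^{-3}$. With Theorem 1, this proves the second assertion.

**The general case.** By Theorem 1, the limit superior is at most $-\lambda_\varepsilon$. Suppose that it is smaller. Then $\|g(t)\|_{\infty,1}\le Ce^{-2\eta_0t}$ for some $\eta_0>0$. For $|v|\le1$, (20), the bound $|g|\le C\mu$ and the Cauchy–Schwarz inequality give
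$$|\mathcal L^+g|\le C\int|g(t,x,z)|\,\big(|v-z|^{-1}+|v-z|\big)\,dz\le C\Big(\int|g(t,x,z)|\,dz\Big)^{1/2}.$$
Hence $X(t)\le Ce^{-\eta_0t}$. By dominated convergence, we can choose $\eta\in(0,\eta_0)$ with $\int_0^\infty e^{\eta s}X(s)\,ds<m_0$.

The set $\{\sigma<\eta/4\}$ has positive measure. By Lebesgue's differentiation theorem on lines, there are $s_0>0$ and a set $U\subset\Omega\times S^2$ of positive measure such that, for $(x,\omega)\in U$,
$$\operatorname{dist}(x,\partial\Omega)>s_0,\qquad\frac1s\int_0^s\sigma(x+s'\omega)\,ds'\le\frac\eta2\quad\text{for }0<s\le s_0 .$$
Let $t$ be large, $(x,v/|v|)\in U$ and $|v|\le s_0/t$. Then $I(s)\le\eta s$ for all $s\le t$. Integrating (23) over these points gives $\|g(t)\|_1\ge c\,t^{-3}e^{-\eta t}$. This contradicts $\|g(t)\|_1\le Ce^{-2\eta_0t}$. ∎
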